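\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{maintheorem*}{Main Theorem}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}^4}
\newcommand{\HB}{\overline{\mathbb{H}}{}^4}
\newcommand{\RZ}{\mathbb{R}\mathcal{Z}}
\newcommand{\tS}{\widetilde{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\hull}{hull}
\DeclareMathOperator{\area}{area}

\begin{document}
\title[The Gromov--Lawson--Thurston conjecture]{Symplectic real moment-angle manifolds and the Gromov--Lawson--Thurston conjecture}
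\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A hyperbolic plane bundle is an oriented plane bundle over a closed oriented surface of genus $g\ge2$ whose total space has a complete metric of curvature $-1$. The Gromov--Lawson--Thurston conjecture predicts that its Euler number is at most $2g-2$ in absolute value. In this paper, we prove this inequality for all complete metrics, including geometrically infinite ones. Equivalently, it holds for the self-intersection number of every incompressible embedded surface in every complete hyperbolic $4$-manifold. The bound comes from a symplectic form on a single real moment-angle manifold. We also construct a flag polytopal $3$-sphere whose real moment-angle manifold has no symplectic finite cover, which answers a question of Choi and Park, and we disprove their conjecture on the cohomology rings associated with flag spheres.
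\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
For almost a century, gluing copies of a polytope by reflections has been a basic way to construct manifolds. It entered toric topology through the work of Davis and Januszkiewicz \cite{DJ}. For a simplicial complex $K$ on $[m]=\{1,\dots,m\}$, the \emph{real moment-angle complex} is
\[
 \RZ_K=\bigcup_{\sigma\in K}\{x\in[-1,1]^m\mid x_i=\pm1\text{ for }i\notin\sigma\}.
\]
If $K$ is the boundary of a simplicial polytope, this is a closed smooth manifold, and it is aspherical exactly when $K$ is flag. Choi and Park \cite{CP} proved that the decomposition by full subcomplexes
\begin{equation}\label{eqn:CP}
 H^p(\RZ_K;\Q)\cong\bigoplus_{\omega\subseteq[m]}\widetilde H^{p-1}(K_\omega;\Q)
\end{equation}
is a grading of the cohomology ring: a product of classes of weights $\omega$ and $\omega'$ has weight $\omega\triangle\omega'$. They showed that the even-dimensional manifolds given by flag spheres are cohomologically symplectic, and asked whether they are symplectic. In dimension four, Choi \cite{Choi} proved that flagness is necessary, except for products of $S^2$ with a surface. One of the main tests in this dimension is the adjunction inequality.

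\begin{theorem}[\cite{Taubes,KM,MST,OS}]\label{thm:adj}
Let $M$ be a closed symplectic $4$-manifold with $b^+>1$. If $F\subset M$ is a smoothly embedded closed connected oriented surface of positive genus, then $F\cdot F\le-\chi(F)$.
\end{theorem}

The same inequality had appeared earlier in hyperbolic geometry. In 1988, Gromov, Lawson and Thurston \cite{GLT} found complete hyperbolic metrics on nontrivial plane bundles over closed surfaces $S$; see also Kuiper \cite{Kuiper} and Kapovich's survey \cite{Kap}. They asked whether the Euler number $\nu$ of such a bundle must satisfy $|\nu|\le|\chi(S)|$, and this is now called the \emph{Gromov--Lawson--Thurston conjecture}. Kapovich proved that $|\nu|$ is bounded by some function of the genus (see \cite{Kap,Bel}), and Ho \cite{Ho} gave bounds under additional hypotheses. Anan'in and Chiovetto \cite{AC} constructed examples with $|\nu|=\frac35|\chi(S)|$. In variable negative curvature there is no bound at all \cite{Anderson}.

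One would like to deduce the conjecture from Theorem~\ref{thm:adj}, but two difficulties arise. First, a hyperbolic $4$-manifold has no preferred symplectic form, and a closed one may have none \cite{AL}. Second, a complete metric need not be geometrically finite. Its limit set might be the whole sphere, in which case there is no boundary at infinity to work with. We overcome both difficulties.

\begin{maintheorem*}
Let $X$ be an oriented complete hyperbolic $4$-manifold. Let $S\subset X$ be a smoothly embedded closed connected oriented surface of genus $g\ge2$ such that $\pi_1(S)\to\pi_1(X)$ is injective. Then
\[
 |S\cdot S|\le 2g-2 .
\]
In particular, if the total space of a smooth oriented plane bundle over $S$ admits a complete hyperbolic metric, then its Euler number is at most $2g-2$ in absolute value.
\end{maintheorem*}

Some authors add to the conjecture the converse statement, that every Euler number in this range occurs. We do not consider the converse.

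In Section~\ref{sec:adj}, we obtain the adjunction inequality in all finite covers of one cusped hyperbolic manifold. The starting point is Martelli's discovery \cite{Martelli} of a link of Lagrangian tori with hyperbolic complement in a product of surfaces. Symplectic covers branched over product tori are also used by Lin and Martelli \cite{LM}.

In Section~\ref{sec:exposed}, we deal with the second difficulty. Cutting the universal cover of $S$ by random hyperplanes, we find periodic subsurfaces whose boundary is relatively short and is everywhere close to an empty half-space. Random walls are used in a related way in percolation theory \cite{MR}.

In Section~\ref{sec:main}, we move such a subsurface into the cusped manifold by a weighted form of a theorem of Bowen \cite{Bowen}, and close it up by reflections in the manner of Scott \cite{Scott} and Agol, Long and Reid \cite{ALR}. A surface closed up by reflections has self-intersection number zero. Following the pattern of \eqref{eqn:CP}, we therefore close it up twice, with complementary weights, and add the two results. This proves the Main Theorem.

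In Section~\ref{sec:examples}, the same device gives a negative answer to the question of Choi and Park, even for finite covers (Theorem~\ref{thm:flag}). We also disprove their conjecture that flagness is equivalent to generation of $H^*(\RZ_K;\Q)$ in degree one (Proposition~\ref{prop:degreeone}).

\section{Adjunction inequality for a right-angled reflection group}\label{sec:adj}
We first fix notation. Let $G$ be the group of orientation-preserving isometries of $\HH$, let $o\in\HH$ be a base point, and put $\HB=\HH\cup S^3$. We write $d$ for the hyperbolic distance, $N_r(A)$ for the closed $r$-neighborhood of $A$, and $\hull A$ for its closed convex hull. For $p\in\HH$ and $x,y\in\HB$, let $|x-y|_p$ be the Euclidean distance in the Poincar\'e ball centered at $p$. The metrics $|\cdot|_p$ and $|\cdot|_q$ are $e^{d(p,q)}$-bi-Lipschitz equivalent.

We freely use three standard facts; see \cite{CDP}. The first is the Morse lemma. The second is the local-to-global principle: a path whose subpaths of a sufficiently large fixed length are quasi-geodesics with given constants is a quasi-geodesic with uniform constants. The third is that $\hull A$ lies within a universal distance of the union of the geodesics joining points of $A$.

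Let $P\subset\HH$ be the right-angled polytope of finite volume with ten facets \cite{PV}. Its facets are indexed by the $2$-element subsets of $\Z_5$, and several facets meet in $\HH$ exactly when their indices intersect pairwise. It has five ideal vertices. The $i$th one has a cubical link, and lies on the six facets whose indices omit $i$. Let $\Gamma$ be the reflection group of $P$, let $\Gamma_0$ be its commutator subgroup, and put $M_0=\HH/\Gamma_0$. This is a manifold made of $2^{10}$ copies of $P$.

For a closed oriented surface $F$ with components $F_i$, put $\|F\|=\sum_i\max(0,-\chi(F_i))$.

\begin{proposition}\label{prop:adj}
One can orient $\HH$ so that $F\cdot F\le\|F\|$ for every closed oriented surface $F$ smoothly embedded in a finite cover of $M_0$.
\end{proposition}
\begin{proof}
We first describe $M_0$ as a link complement, as in \cite{Martelli}. The indices $\{i,i+1\}$ span a pentagon in the nerve of $P$, and so do the indices $\{i,i+2\}$. The nerve is the join of these pentagons with the open stars of five edges removed, namely the edges joining $\{i-1,i+1\}$ to $\{i-2,i+2\}$. These edges are dual to five disjoint square faces of the product of two pentagons. Truncating these squares, and truncating the ideal vertices of $P$, gives combinatorially equivalent simple polytopes. They are diffeomorphic as manifolds with corners \cite{Davis}.

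Let $C_5$ be the boundary of a pentagon, so that $\RZ_{C_5}$ is a surface of genus $5$. It follows that $M_0$ is diffeomorphic to the complement of disjoint tori $\alpha\times\beta$ in
\[
 \RZ_{C_5\star C_5}=\RZ_{C_5}\times\RZ_{C_5},
\]
where $\alpha$ and $\beta$ are components of the curves $\{x_i=0\}$. Each such component meets another one exactly once, so it is nonzero in homology.

The tori are Lagrangian for a product form $\Omega$, and we perturb $\Omega$ as in \cite{Gompf}. Choose a closed $2$-form $\eta$ with nonzero integral over every torus. After adding an exact form, it restricts to an area form on each. For small $t>0$, the form $\Omega+t\eta$ is symplectic and the tori are symplectic. Each torus $T$ has trivial normal bundle, and hence a neighborhood $T\times D^2$ with the form $\Omega_T+d\varrho\wedge d\theta$, where $\varrho=r^2/2$.

A connected finite cover of $T\times(D^2\setminus0)$ can be written as
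\[
 T'\times(D^2\setminus0)\ni(x,\varrho,\theta)\longmapsto(\pi(x),\varrho,k\theta+f(x)),
\]
where $\pi\colon T'\to T$ is a covering, $k\ge1$ and $f\colon T'\to\R/2\pi\Z$. The pulled-back form $\pi^*\Omega_T+k\,d\varrho\wedge d\theta+d\varrho\wedge df$ extends to a symplectic form on $T'\times D^2$. Thus every finite cover $M$ of $M_0$ is an open subset of a closed symplectic manifold. The latter maps to $\RZ_{C_5}\times\RZ_{C_5}$ with positive degree, so it has $b^+>1$. We use the symplectic orientation and apply Theorem~\ref{thm:adj} to the components of $F$. Spherical components have square zero because $M$ is aspherical.
\end{proof}

The translates of $P$ are called \emph{chambers}, their ideal vertices are called \emph{cusp points}, and the fixed hyperplanes of the reflections in $\Gamma$ are called \emph{walls}. Distinct walls are disjoint or orthogonal. A \emph{$\Gamma$-half-space} is a component of the complement in $\HB$ of the closure of a wall. Put $h(p)=d(p,\Gamma o)$. The part of $P$ where $h>t$ has volume $O(e^{-3t})$, so
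\begin{equation}\label{eqn:integrable}
 \int_P e^{2h}<\infty .
\end{equation}

\begin{lemma}\label{lem:cover}
For every $\kappa>0$ there is a constant $c_\kappa$ with the following property. For any $p\in\HH$ and any round circle in $S^3$, the points of the circle other than cusp points are covered by at most $c_\kappa e^{h(p)}$ $\Gamma$-half-spaces of $|\cdot|_p$-diameter at most $\kappa$.
\end{lemma}
\begin{proof}
If $\xi\in S^3$ is not a cusp point, a ray from the interior of $P$ to $\xi$ crosses infinitely many walls. So $\xi$ lies in arbitrarily small $\Gamma$-half-spaces. If $\xi$ is a cusp point, put it at $\infty$ in the upper half-space model. The walls through it form three orthogonal periodic families of vertical hyperplanes, so six arbitrarily small $\Gamma$-half-spaces cover a punctured neighborhood of $\xi$ in $S^3$. By compactness, finitely many small $\Gamma$-half-spaces cover all points of $S^3$ other than cusp points. This proves the lemma when $h(p)$ is at most any given number.

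When $h(p)$ is large, $p$ is deep in one of the five cusps. We may take $p=(0,T)\in\R^3\times\R_+$, with $T$ comparable to $e^{h(p)}$. By translating a finite cover of a fundamental cube, we obtain a periodic, locally finite family of bounded $\Gamma$-half-spaces covering the non-cusp points of $\R^3$. Their $|\cdot|_p$-diameters are $O(1/T)$. Six vertical $\Gamma$-half-spaces of diameter at most $\kappa$ cover the complement of a cube of side $O(T/\kappa)$. Inside this cube, a circle meets $O(T/\kappa)$ members of the periodic family.
\end{proof}

\section{Exposed subsurfaces of an incompressible surface}\label{sec:exposed}
Let $S\subset X$ be as in the Main Theorem. Passing to a cover, we assume that $X=\HH/\Lambda$ with $\Lambda=\pi_1(S)$. Conjugating $\Lambda$ by a reflection if necessary, we assume that $\nu=S\cdot S\ge0$ for the orientation of Proposition~\ref{prop:adj}.

Take a normal push-off of $S$ meeting $S$ transversally in exactly $\nu$ points, all positive. Approximate both surfaces in the piecewise $C^1$ sense by geodesic triangles with generic vertices, using one fine triangulation of $S$. We obtain $\Lambda$-equivariant piecewise smooth maps $\iota_\pm\colon\tS\to\HH$ of the universal cover, sending triangles to geodesic triangles, with the following properties.
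\begin{enumerate}
\item[(T1)] Each $\iota_\pm$ is an embedding whose vertex links are unknotted.
\item[(T2)] The two images meet only at interior points of triangles, transversally and positively.
\item[(T3)] For each triangle $t$, the set $|t|=\iota_+(t)\cup\iota_-(t)$ has diameter less than $\rho$.
\end{enumerate}
There are $\nu$ orbits of intersection points. The number $\rho\le10^{-3}$ is a universal constant, chosen in Lemma~\ref{lem:convex}.

In this section we identify $\tS$ with its image under $\iota_+$. We also fix a hyperbolic metric on $S$, and write $d_S$ for the resulting distance on $\tS$. From now on, \emph{the constants in $O(\cdot)$ and the positive constants $c,c',c_0,c_1$ depend only on these data}. Since $\Lambda$ is discrete and $S$ is compact, a ball of radius $r$ meets $|t|$ for only $O(e^{3r})$ triangles $t$. For the same reason, a bound on $d(x,y)$ gives a bound on $d_S(x,y)$ for $x,y\in\tS$.

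\begin{definition}
A \emph{subsurface} is a nonempty proper set $Y$ of triangles of $\tS$ which is connected through edges. Put $|Y|=\bigcup_{t\in Y}|t|$. A \emph{boundary edge} is an edge of exactly one triangle of $Y$, and its ends are \emph{boundary vertices}. We call $Y$ \emph{$\kappa$-exposed} if a point $\xi_v\in S^3$ is given for each boundary vertex $v$ so that
\begin{enumerate}
\item[(E1)] $|y-\xi_v|_v>\kappa$ for all $y\in|Y|$, and
\item[(E2)] $|\xi_v-\xi_{v'}|_v<0.01$ for every boundary edge $vv'$.
\end{enumerate}
We call $Y$ \emph{periodic} if $Y$ and the assignment $v\mapsto\xi_v$ are invariant under a convex cocompact free subgroup $H<\Lambda$, and $Y/H$ is finite. In this case $a(Y)$ and $b(Y)$ denote the numbers of $H$-orbits of triangles and of boundary edges.
\end{definition}

Our aim is to find exposed periodic subsurfaces with $b(Y)/a(Y)$ small. We need three lemmas. For each vertex $v$ of $\tS$, fix equivariantly a finite ordered set $\Xi_v\subset S^3$ which is $10^{-3}$-dense for $|\cdot|_v$.

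\begin{lemma}\label{lem:convex}
Let $C\subset\HH$ be closed and convex. If a subsurface $Y$ is a component of the set of triangles meeting $N_1(C)$, then $Y$ is $0.9$-exposed, with $\xi_v\in\Xi_v$.
\end{lemma}
\begin{proof}
The boundary edges of $Y$ miss $N_1(C)$, while $|Y|\subset N_{1+\rho}(C)$. For a boundary vertex $v$, let $\xi^0_v$ be the endpoint of the ray from the nearest point of $C$ through $v$. The hyperplane orthogonal to this ray at distance $\rho$ beyond $v$ separates $|Y|$ from $\xi^0_v$. Hence $|y-\xi_v^0|_v\ge1-\rho$ for $y\in|Y|$.

The nearest-point projection to $C$ is $1$-Lipschitz, and $d(v,C)>1$. So for a boundary edge $vv'$, the distance $|\xi^0_v-\xi^0_{v'}|_v$ is at most a universal multiple of $\rho$. We choose $\rho$ so that it is less than $0.005$, and let $\xi_v$ be the first point of $\Xi_v$ nearest to $\xi_v^0$.
\end{proof}

\begin{lemma}\label{lem:folner}
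For every $\eta>0$, there are a convex cocompact free subgroup $H_0<\Lambda$ and an $H_0$-invariant $d_S$-convex region $\Sigma\subset\tS$ with compact quotient such that the length of $\partial\Sigma/H_0$ is at most $\eta\cdot\area(\Sigma/H_0)$.
\end{lemma}
\begin{proof}
Take the $k$-fold cyclic cover of $S$ dual to a nonseparating simple closed geodesic of length $l$, and cut it along one lift of the geodesic. The result has area $k\cdot\area(S)$, boundary length $2l$, and a free fundamental group $\Phi<\Lambda$, of rank $r$ say. Its universal cover is a convex region in $\tS$, tiled by the $\Phi$-translates of a right-angled polygon $Q$. The dual graph of the tiling is the Cayley tree of a basis of $\Phi$, and the union of the tiles over any subtree is convex.

Let $0<p<1$, and choose $\delta>0$ with $(1-p)e^{3\delta}<1$. Call $f\in\Phi$ \emph{slow} if $d(o,fo)<\delta|f|$, where $|f|$ is the word length. There are $O(e^{3\delta n})$ slow words of length $n$. Hence there is $L$ with
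\[
 \sum_{f\text{ slow},\ |f|\ge L}(1-p)^{|f|}<p .
\]
By the local-to-global principle, there is $L'$ such that the reduced words with no slow subword of length in $[L,L']$ trace uniform quasi-geodesics in $\HH$.

Choose a finite quotient of $\Phi$ whose Cayley graph has girth greater than $L'$. Delete each edge independently with probability $p$. Then delete one edge from each surviving path labeled by a slow word of length in $[L,L']$. The expected number of deleted edges is at most $(r+1)p$ per vertex. So, for some outcome, some component has at most $2(r+1)p$ missing half-edges per vertex.

Let $H_0$ be the fundamental group of this component. Its universal cover is a subtree which embeds quasi-isometrically in $\HH$, so $H_0$ is convex cocompact. Let $\Sigma$ be the corresponding union of tiles. The ratio of boundary length to area is at most
\[
 \frac{2l+2(r+1)p\operatorname{diam}Q}{k\cdot\area(S)} .
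\]
We choose first $k$ large and then $p$ small.
\end{proof}

Let $\mu$ be the invariant measure on the space of all hyperplanes of $\HH$.

\begin{lemma}\label{lem:lines}
There is a $\Lambda$-invariant family $\cL$ of $d_S$-geodesic lines with the following property. Let $z\in\HH$, and let $t',t''$ be triangles. Consider the hyperplanes which separate $N_3(z)$ from $N_3(\ell)$ for some $\ell\in\cL$ separating $t'$ from $t''$ in $\tS$. They form a set of measure at least $c\,d_S(t',t'')-c'$.
\end{lemma}
\begin{proof}
Take finitely many closed geodesics which fill $S$. Every geodesic segment of some fixed length crosses one of them transversally. We may assume that they are all loxodromic in $G$. Indeed, suppose that $\gamma\in\Lambda$ is parabolic, and choose $\beta\in\Lambda$ moving its fixed point. For large $k$, the element $\gamma^k\beta\gamma^k$ is loxodromic, being conjugate to $\gamma^{2k}\beta$. Its axis in $\tS$ converges to that of $\gamma$, so replacing $\gamma$ by it preserves the crossing property.

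Let $\cL$ consist of all lifts of these geodesics. Each line is at bounded Hausdorff distance from a geodesic of $\HH$, its \emph{axis}. Each unit ball in $\HH$ meets $O(1)$ lines. The number of lines separating $t'$ from $t''$ grows at least linearly with $d_S(t',t'')$.

Fix $r\ge5$ so that $N_3(\ell)$ always lies within $r-1$ of the axis of $\ell$. Discard the $O(1)$ lines whose axes meet $N_{2r}(z)$. For any other line, let $p_\ell$ be the point at distance $r$ from the axis on the perpendicular from $z$. The hyperplane orthogonal to this perpendicular at $p_\ell$ separates $N_3(z)$ from $N_3(\ell)$. So do all hyperplanes in a neighborhood of it of fixed size, and the projection of $z$ to each of them lies within $1$ of $p_\ell$. The size is uniform because, up to isometry, only $z$ varies, and it varies in a ray with compact closure in $\HB$. These neighborhoods have a fixed positive measure. By the condition on the projection of $z$, a hyperplane belongs to $O(1)$ of them.
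\end{proof}

\begin{theorem}\label{thm:exposed}
For every $\varepsilon>0$, there is a $0.8$-exposed periodic subsurface $Y$ with $b(Y)<\varepsilon\,a(Y)$.
\end{theorem}
\begin{proof}
We will choose a small $q>0$, then a large integer $R_0$, and then a small $\eta>0$. Let $H_0$ and $\Sigma$ be given by Lemma~\ref{lem:folner}, and let $\sigma$ be the number of $H_0$-orbits of triangles meeting $\Sigma$. Let $\cT$ be the set of triangles meeting $N_3(\hull\Sigma)$. Since $H_0$ is convex cocompact, $\cT$ has a finite set $\cT_0$ of orbit representatives.

\smallskip
\emph{Step 1: a random family.}
Take a Poisson process of hyperplanes with intensity $q\mu$. It divides $\HH$ into closed convex cells. Consider a cell $Z$ and a component $\cC$ of the set of triangles meeting $N_1(Z)$, such that $A=\Sigma\cap\bigcup\cC$ is nonempty. Put
\[
 C=Z\cap N_2(\hull A).
\]
Take all components $Y$ of the set of triangles of $\cC$ meeting $N_1(C)$. Doing this for all pairs $(Z,\cC)$ gives a random family of subsurfaces of $\cT$, whose law is $H_0$-invariant. Since $C\subset Z$, Lemma~\ref{lem:convex} shows that every member is $0.9$-exposed.

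If $t\in\cC$ meets $\Sigma$, a point of $Z$ within $1$ of $t$ is within $2$ of $A$, so $t$ meets $N_1(C)$. In particular, each triangle meeting $\Sigma$ lies in some member. On the other hand, $t$ lies in at most $2^{n_t}$ members, where $n_t$ is the number of Poisson hyperplanes meeting $N_2(t)$. The variable $n_t$ is Poisson with mean $O(q)$.

Let $\mathbf a$ be the expected number of pairs $(Y,t)$ with $t\in Y\cap\cT_0$. Let $\mathbf b$ be the same expectation, with each pair weighted by the number of boundary edges of $Y$ in $t$. We have $\mathbf a\ge\sigma$, and we claim that $\mathbf b<\varepsilon\sigma$ for suitable parameters.

\smallskip
\emph{Step 2: the expected boundary.}
Suppose that $t\in Y$ meets $\Sigma$. If its three neighbors meet $\Sigma$ and $n_t=0$, then they lie in $Z$, and hence in $Y$. So the triangles meeting $\Sigma$ contribute $O((q+\eta)\sigma)$ to $\mathbf b$.

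Suppose that $t\in Y$ misses $\Sigma$. It lies within a universal distance of a point $z$ on a segment $[x,y]\subset\HH$ with $x,y\in A$. Let $\gamma\subset\Sigma$ be the $d_S$-geodesic from $x$ to $y$. If $d(z,\gamma)\le R_0$, then the $d_S$-distance from $t$ to $\partial\Sigma$ is bounded in terms of $R_0$. Such triangles contribute at most $c(R_0)\eta\sigma$, where $c(R_0)$ is independent of $\eta$.

Assume that $d(z,\gamma)>R_0$. Choose $w\in[x,y]$ maximizing $d(w,\gamma)-d(w,z)/4$, and put $R=d(w,\gamma)$. Then $R>R_0$ and $d(w,z)\le4R$. Move from $w$ a distance $4R$ in each direction along $[x,y]$, stopping if an endpoint is reached. By maximality, the two points obtained are within $2R$ of $\gamma$. Join them to nearest points $x',y'\in\gamma$. The two joining segments and the arc of $\gamma$ between $x'$ and $y'$ form a path which avoids the open $R$-ball about $w$. Its radial projection to the boundary of the ball joins antipodal points, so the path has length at least $\pi\sinh R$. Therefore
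\[
 d_S(x',y')\ge ce^R,\qquad d(z,x')\le10R,\qquad d(z,y')\le10R .
\]

Let $t'$ and $t''$ be triangles containing $x'$ and $y'$. A line $\ell\in\cL$ separating them also separates $x$ from $y$. So it meets the connected set $\bigcup\cC$, and comes within $1+\rho$ of $Z$. A fixed vertex $z_t$ of $t$ is also within $1+\rho$ of $Z$. Hence the process contains none of the hyperplanes given by Lemma~\ref{lem:lines} for $(z_t,t',t'')$. These hyperplanes miss $N_2(t)$, so this event is independent of $n_t$.

For $k\le R<k+1$, the triple $(t,t',t'')$ lies in one of $\sigma e^{O(k)}$ orbits, since $t'$ meets $\Sigma$ and the other two triangles are within $O(k)$ of it. Altogether,
\[
 \frac{\mathbf b}{\sigma}\le O(q+\eta)+c(R_0)\eta+\sum_{k\ge R_0}e^{O(k)}\exp\bigl(-q(ce^k-c')\bigr).
\]
The series converges. Choosing $q$, $R_0$ and $\eta$ in this order, we obtain $\mathbf b<\varepsilon\sigma\le\varepsilon\mathbf a$.

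\smallskip
\emph{Step 3: a periodic subsurface.}
We use gluing equations over a free group, as in \cite{Bowen,KN}. Fix a basis of $H_0$ and a large integer $n$. For $f\in H_0$, let $\cT(f)$ be the union of the sets $f'\cT_0$ with $|f^{-1}f'|\le n$. Decorate each triangle of a member $Y$ with its boundary edges and the points $\xi_v$ at their ends. The \emph{pattern} of $Y$ on a set of triangles is its decorated intersection with that set.

There are finitely many patterns on $\cT(1)$. For a nonempty one $\tau$, let $\lambda(\tau)<\infty$ be the expected number of members with this pattern. For a basis element $s$ and a nonempty pattern $\pi$ on $\cT(1)\cap\cT(s)$, invariance gives
\begin{equation}\label{eqn:gluing}
 \sum_{\tau\text{ restricts to }\pi}\lambda(\tau)=\sum_{s\tau\text{ restricts to }\pi}\lambda(\tau).
\end{equation}
These equations have integer coefficients, and $\mathbf a,\mathbf b$ are linear in $\lambda$. So we may replace $\lambda$ by a nonnegative integer solution with the same support and with $\mathbf b<\varepsilon\mathbf a$.

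Take $\lambda(\tau)$ vertices labeled $\tau$. For each $(s,\pi)$, join the vertices counted on the left of \eqref{eqn:gluing} bijectively to those counted on the right, by edges labeled $s$. The universal cover of a component of this finite graph is a subtree $T$ of the Cayley tree of $H_0$, with labels $\tau(f)$. Put $Y'=\bigcup_{f\in T}f\tau(f)$.

Suppose that $t\in f'\tau(f')$ with $f'\in T$, and that $t\in\cT(f)$ for some $f\in H_0$. Balls in a tree are convex, so $t\in\cT(f'')$ for every $f''$ between $f'$ and $f$. Inductively, each such $f''$ lies in $T$, and $t\in f''\tau(f'')$ with the same decoration. Thus, if $t\in Y'\cap f\cT_0$, then $Y'$ agrees on $\cT(f)$ with a $0.9$-exposed subsurface. For large $n$, the decorations therefore describe the actual boundary of $Y'$, and (E2) holds.

Among the components of the various sets $Y'$, one component $Y$ satisfies $b(Y)<\varepsilon a(Y)$. Here $H$ is the stabilizer of $Y$ in the deck group of $T$. It acts cocompactly on the connected set $Y$, so it is a finitely generated subgroup of $H_0$. Hence it is free and convex cocompact.

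It remains to check (E1). Let $v$ be a boundary vertex and $y\in|Y|$. The set $\cT$ is quasi-isometric to a tree and quasi-isometrically embedded in $\HH$. So a chain of triangles of $Y$ from $v$ to $y$ passes within a distance $\beta$ of every point of $[v,y]$, where $\beta$ depends on $\cT$ but not on $n$. Consequently there is $r$, independent of $n$, such that $|y-y'|_v<0.1$ for some $y'\in|Y|\cap N_r(v)$. For large $n$, local agreement gives $|y'-\xi_v|_v>0.9$. Hence $|y-\xi_v|_v>0.8$.
\end{proof}

\section{Self-intersection number of an incompressible surface}\label{sec:main}
We first move an exposed subsurface into $\Gamma_0$. Without the function $u$, the next lemma is \cite[Theorem~1.2]{Bowen}, and the proof follows Bowen's method. We give $\Gamma_0\backslash G$ its invariant probability measure.

\begin{lemma}\label{lem:bowen}
Let $H<G$ be a convex cocompact free group with a fixed basis. Let $u$ be a positive integrable Borel function on $\Gamma_0\backslash G$, and let $V$ be a neighborhood of $1\in G$. Then there are a subgroup $H'<H$ of finite index, a homomorphism $\varphi\colon H'\to\Gamma_0$ and a map $\psi\colon H\to G$ such that
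\[
 \psi(fs)\in\psi(f)sV,\qquad \psi(f'f)=\varphi(f')\psi(f)
\]
for all $f\in H$, $f'\in H'$ and basis elements $s$, and such that the average of $u(\Gamma_0\psi(f))$ over $f\in H'\backslash H$ is at most $2\int u$.
\end{lemma}
\begin{proof}
Choose a $\Gamma$-invariant family of horoballs at the cusp points, with mutual distances greater than all $d(o,so)$. For $x=\Gamma_0g$, call the edge $(x,xs)$ \emph{rigid} if $go$ and $gso$ both lie in horoballs, necessarily in the same one. The ends of all other edges lie in a compact set. Partition it into finitely many Borel sets $B_i$ such that $x'\in xV$ whenever $x,x'\in B_i$. Label a nonrigid edge $(x,xs)$ by $(s,i)$, where $xs\in B_i$.

The \emph{block} of $x$ is the subtree of those $f\in H$ for which the path from $x$ to $xf$ consists of rigid edges. Its vertex $f$ carries the \emph{state} $xf$. If the block is infinite, the $g$-image of the limit set of $H$ contains a cusp point. The limit set has measure zero and there are countably many cusp points, so almost every block is finite.

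Let $w(x)$ be the integer vector which counts, for each label, the outgoing minus the incoming edges at $x$. By invariance of the measure, $\int w=0$. Invariance also shows that averaging a function over the states in the block of $x$ does not change its integral. The mean of an integrable map to a finite-dimensional vector space lies in the convex hull of its values. Thus $(0,\int u)$ is a convex combination of the averages of $(w,u)$ over finitely many blocks.

The averages of $w$ are rational, so we can perturb the coefficients to rational ones which still give zero in the first component. Clearing denominators, we obtain a finite disjoint union of blocks on which $w$ has sum zero and $u$ has average at most $2\int u$. Match the outgoing and incoming edges with equal labels. This gives a finite right $H$-set with states $x(z)$ such that $x(zs)=x(z)\,s\,v(z,s)$ for some $v(z,s)\in V$.

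Choose an orbit $z_0H$ on which the average of $u$ is at most $2\int u$, and let $H'$ be the stabilizer of $z_0$. Let $\psi(1)$ represent $x(z_0)$, and define $\psi$ by $\psi(fs)=\psi(f)\,s\,v(z_0f,s)$. Then $\Gamma_0\psi(f)=x(z_0f)$, and $\varphi(f')=\psi(f')\psi(1)^{-1}$ has the required properties.
\end{proof}

\begin{proposition}\label{prop:move}
Let $Y$ be a $0.8$-exposed periodic subsurface. After replacing its group $H$ by a subgroup of finite index, one can embed $H$ as a convex cocompact subgroup of $\Gamma_0$, and find new equivariant maps $\iota_\pm$ on $Y$ and new equivariant points $\xi_v$, so that the following hold.
\begin{enumerate}
\item Conditions \textup{(T1)--(T3)} hold on $Y$, with links considered at interior vertices. The same pairs of triangles meet as before, and each unit ball meets $O(1)$ of the sets $|t|$.
\item The subsurface $Y$ is $0.7$-exposed.
\item $\sum_v e^{2h(v)}=O(b(Y))$, where $v$ runs over the $H$-orbits of boundary vertices.
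\end{enumerate}
Here vertices are identified with their images under the new map $\iota_+$.
\end{proposition}
\begin{proof}
Choose representatives $v_0$ of the $H$-orbits of vertices of $Y$. Apply Lemma~\ref{lem:bowen} to $u(\Gamma_0g)=\sum e^{2h(gv_0)}$, where the sum is over the representatives of boundary vertices. By \eqref{eqn:integrable}, we have $\int u=O(b(Y))$. Send the vertex $fv_0$ to $\psi(f)\iota_\pm(v_0)$, extend by geodesic triangles, and replace $\xi_{fv_0}$ by $\psi(f)\xi_{v_0}$. Then (3) holds for the group $H'$.

As $V$ shrinks, $\psi(f)^{-1}\psi(ff_1)$ converges to $f_1$ for each $f_1\in H$, uniformly in $f$. By the local-to-global principle, $f\mapsto\psi(f)o$ is a quasi-isometric embedding whose constants are uniform for small $V$. So $\varphi$ is injective with convex cocompact image, and triangles which are far apart in $H$ stay far apart. Triangles at bounded distance in $H$ form finitely many configurations, each of which changes arbitrarily little. This proves (1) and (E2).

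By the Morse lemma, the end of a long uniform quasi-geodesic from $o$ is $|\cdot|_o$-close to the end of any long initial part of it. Hence $\psi(f)^{-1}\psi(ff_1)\iota_\pm(v_0)$ converges to $f_1\iota_\pm(v_0)$ in $|\cdot|_o$, uniformly in both $f$ and $f_1$. This gives (E1) with the constant $0.7$.
\end{proof}

We now fix $Y$ and $H<\Gamma_0$ as in Proposition~\ref{prop:move}. Put $b=b(Y)$, and let $n$ be $a(Y)$ divided by the number of triangles of $S$. The numbers of triangles of $Y/H$ lying over two adjacent triangles of $S$ differ by at most $b$, so each of them is $n+O(b)$. Moreover, only $O(b)$ triangles of $Y/H$ are within a given combinatorial distance of the boundary. It follows that
\begin{equation}\label{eqn:count}
 \#\bigl((\iota_+Y\cap\iota_-Y)/H\bigr)=\nu n+O(b),\qquad
 \sum_v\Bigl(\frac{\deg v}{6}-1\Bigr)=(2g-2)n+O(b),
\end{equation}
where $v$ runs over the $H$-orbits of interior vertices.

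We regard $Y$ as an oriented surface with boundary by gluing its triangles along edges only. This may split a boundary vertex into $O(1)$ vertices. Each boundary vertex $v$ is then the initial vertex of exactly one oriented boundary edge $vv'$. Let $J$ be the band between $\iota_+\partial Y$ and $\iota_-\partial Y$, with two geodesic triangles for each boundary edge. We orient it so that $\iota_+Y-\iota_-Y-J$ is the boundary of the prism chain, which lies in $N_{0.1}(|Y|)$.

\begin{lemma}\label{lem:collar}
There are $H$-invariant collars $L_\pm$ attached to $\iota_\pm\partial Y$, made of geodesic triangles and possibly singular, and $H$-invariant families $\cU_\pm$ of $\Gamma$-half-spaces, with the following properties.
\begin{enumerate}
\item A member of $\cU_+$ and a member of $\cU_-$ have disjoint closures. Every member misses $\cQ=N_{0.1}(|Y|)\cup L_+\cup L_-$, while its wall meets $\cQ$.
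\item Each boundary segment of the chain $A_\pm=\iota_\pm Y+L_\pm$ lies in the wall of a member of $\cU_\pm$.
\item Call a triangle of $A_+$, $A_-$ or $J$ \emph{exceptional} unless it is a triangle of $\iota_\pm Y$ without boundary vertices. There are $O(b)$ $H$-orbits of intersecting pairs of triangles in which at least one triangle is exceptional. Here the two triangles may coincide.
\end{enumerate}
\end{lemma}
\begin{proof}
For a boundary vertex $v$, put $O_v=\{y\in\HB\mid|y-\xi_v|_v\le0.2\}$. We use the Gromov product
\[
 (y|w)_v=\tfrac12\bigl(d(v,y)+d(v,w)-d(y,w)\bigr),
\]
extended to $y\in S^3$. If $y\in O_v$ and $w\in|Y|$, then $|y-w|_v>0.5$, so $(y|w)_v\le c_0$. Since
\begin{equation}\label{eqn:gromov}
 (y|w)_v+(y|v)_w=d(v,w),
\end{equation}
the sets $O_v$ and $O_w$ can meet only if $d(v,w)\le2c_0$.

Let $E_v$ be the convex hull of $N_1(v)$ and all $O_w$ with $d(v,w)\le2c_0$. It lies within a universal distance of the cone from $v$ over these sets. Hence $(y|w)_v\le c_1$ for all $y\in E_v$ and $w\in|Y|$. By \eqref{eqn:gromov}, $E_v$ meets $E_w$ only if $d(v,w)\le2c_1$. Taking $w=y$ shows that $E_v\cap|Y|\subset N_{c_1}(v)$. So $E_v$ meets $O(1)$ of the sets $E_w$ and $|t|$, and $h(w)=h(v)+O(1)$ for those $w$.

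\smallskip
\emph{Arcs at infinity.}
We choose equivariantly points $\xi_v^\pm\in S^3$ within $0.01$ of $\xi_v$, and circular arcs $\gamma_v^\pm\subset S^3$ from $\xi_v^\pm$ to $\xi_{v'}^\pm$ within $0.1$ of $\xi_v$, all distances being measured in $|\cdot|_v$. We require that the arcs contain no cusp points, and that $\gamma_v^-$ has $|\cdot|_v$-distance at least $c$ from every $\gamma_w^+$.

To achieve this, choose the positive points and arcs first. Only $O(1)$ positive arcs meet $O_v$, so $\xi_v^-$ can be chosen at a definite distance from all of them. The circles through two points form a two-parameter family, in which those meeting a given arc that misses both points form a closed null set. So there is a short arc from $\xi_v^-$ to $\xi_{v'}^-$ missing the positive arcs. The configurations of two points and $O(1)$ arcs at a definite distance from them form a compact set, if degenerate arcs and coinciding points are allowed. Hence the clearance can be bounded below uniformly. Generic choices avoid the countably many cusp points.

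\smallskip
\emph{Chains of half-spaces.}
By Lemma~\ref{lem:cover}, we can choose equivariantly for each arc $\gamma_v^\pm$ a sequence of $O(e^{h(v)})$ small $\Gamma$-half-spaces meeting it, such that consecutive terms intersect, the first contains $\xi_v^\pm$, and the last contains $\xi_{v'}^\pm$. We take the constant $\kappa$ of that lemma so small that they lie in $O_v$, and that positive and negative ones have disjoint closures. This $\kappa$ is uniform, because $|\cdot|_v$ and $|\cdot|_w$ are uniformly comparable when $O_v$ meets $O_w$. Let $D_0\subset\HH$ be the complement of all these half-spaces. It is convex and contains $N_{0.1}(|Y|)$.

Concatenate the sequences of each sign along $\partial Y$. Replace each term, equivariantly, by a maximal chosen half-space containing it. Such a half-space exists by local finiteness of the walls, and it has the same sign. Let $\cU_\pm$ consist of the new terms. Two distinct maximal half-spaces which intersect have orthogonal walls, since they are not nested and both miss $|Y|$.

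For consecutive terms $U,U'$, with $U'$ in the sequence of $v$, let $y$ be the orthogonal projection of $v$ to the intersection $\Pi$ of their walls. We claim that $y\in D_0$. Otherwise $y$ lies in a maximal half-space $U''$. It is distinct from $U$ and $U'$ and intersects both, so the reflection in its wall preserves $\Pi$. The projection to $\Pi$ then preserves the two sides of this wall. This is impossible, as $v\notin U''$.

These points form a polygonal path along each component of $\partial Y$, with one segment in the wall of each term. Let $y_v,\dots,y_{v'}$ be the part belonging to the sequence of $v$. Cone the path $y_v,\dots,y_{v'},\iota_\pm(v')$ from $\iota_\pm(v)$. These cones form the collar $L_\pm\subset D_0$, and (1) and (2) follow.

Each new term for $v$ lies in some $O_w$ meeting $O_v$. So the cone at $v$ consists of $O(e^{h(v)})$ triangles in $E_v$. The other exceptional triangles at $v$ also lie in $E_v$, and there are $O(1)$ of them. Thus the number in (3) is $O(\sum_ve^{2h(v)})$, which is $O(b)$ by Proposition~\ref{prop:move}(3).
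\end{proof}

Let $D\subset\HH$ be the complement of all $\Gamma$-half-spaces missing $\cQ$. It is an $H$-invariant convex union of chambers, and hence a right-angled polyhedron. Let $W$ be generated by the reflections in its facets. By Poincar\'e's theorem, $W$ is a right-angled Coxeter group with strict fundamental domain $D$. By Lemma~\ref{lem:collar}(1), each member of $\cU_\pm$ is maximal among the $\Gamma$-half-spaces missing $\cQ$. The projection argument above, applied to interior points of $D$, shows that its wall contains a facet of $D$.

\begin{lemma}\label{lem:index}
The subgroup $\Delta=W\rtimes H$ has finite index in $\Gamma$.
\end{lemma}
\begin{proof}
We must show that $D$ contains finitely many $H$-orbits of chambers. Let $\Omega_H\subset S^3$ be the domain of discontinuity of $H$. The quotient $(\HH\cup\Omega_H)/H$ is compact. So it suffices to find a neighborhood of each $\xi\in\Omega_H$ which meets finitely many chambers of $D$.

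Since $\cQ/H$ is compact, $\cQ$ does not accumulate at $\xi$. If $\xi$ is not a cusp point, it lies in a $\Gamma$-half-space missing $\cQ$, and hence missing $D$. If $\xi$ is a cusp point, put it at $\infty$. Then $\cQ$ is bounded in the upper half-space model, so $D$ lies in a box bounded by six vertical walls. The high part of this box meets finitely many chambers.
\end{proof}

\begin{theorem}\label{thm:inequality}
We have $\nu n\le(2g-2)n+O(b)$.
\end{theorem}
\begin{proof}
Let $\det\colon\Delta\to\{\pm1\}$ be the orientation character. Define a character $\theta_+$ of $\Delta$ to be $-1$ on the reflections in the walls of $\cU_+$, and $+1$ on $H$ and on the other generators of $W$. Put $\theta_-=\theta_+\det$. It is $-1$ on the complementary set of generators, which includes the reflections in the walls of $\cU_-$. By Lemma~\ref{lem:collar}(2), the locally finite chains
\[
 z_\pm=\sum_{r\in W}\theta_\pm(r)\,rA_\pm
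\]
are cycles. The group $\Delta$ acts on $z_\pm$ by the character $\theta_\pm$.

Choose a normal subgroup $\Gamma'<\Delta$ of finite index $m$, contained in $\Gamma_0\cap\ker\theta_+\cap\ker\theta_-$. By Lemma~\ref{lem:index}, $M=\HH/\Gamma'$ is a finite cover of $M_0$. The chains $z_\pm$ descend to compact cycles in $M$, which contain $m$ copies of each $H$-orbit of triangles. By residual finiteness, we may assume that the injectivity radius of $M$ along them is much larger than the diameters of all the triangles. A reflection in $\Delta$ reverses the orientation of $M$ and preserves $z_\pm$ up to sign. Therefore
\begin{equation}\label{eqn:isotropic}
 z_+\cdot z_+=z_-\cdot z_-=0 .
\end{equation}

Consider $z=z_++z_-$. An element $r$ with $\det r=1$ contributes $\pm r(A_++A_-)$. An element with $\det r=-1$ contributes $\pm r(A_+-A_-)$, and we replace this by the homologous chain $\pm r(L_+-L_-+J)$. Gluing the triangles along the cancelling edges gives a closed oriented triangulated surface $F$, with a map to $M$ representing $z$. It contains $m/2$ copies of each $H$-orbit of triangles of $\iota_+Y$ and of $\iota_-Y$. We regard $z_\pm$ as maps of triangulated surfaces in the same way.

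If copies $rt$ and $r't'$ of two triangles meet, then $t$ and $t'$ share a point fixed by $r^{-1}r'$. The facets of $D$ through that point contain a common vertex of $t$. So there are at most $3\cdot2^4$ possibilities for $r^{-1}r'$. By Lemma~\ref{lem:collar}(3), only $O(mb)$ intersecting pairs of triangles in $M$ involve an exceptional triangle. In particular, there are $O(mb)$ exceptional triangles. Since $-\chi(F)=\sum_v(\deg v/6-1)$, equation \eqref{eqn:count} gives
\begin{equation}\label{eqn:euler}
 -\chi(F)\le m(2g-2)n+O(mb).
\end{equation}

Take second derived subdivisions, so that our surfaces become simplicial complexes, keeping the intersection points of (T2) inside triangles. Move the vertices slightly into general position and straighten. Within each surface, two triangles with a common face now meet only in that face. Any other two triangles meet in at most one point, transversally. The number of intersecting pairs involving exceptional triangles is still $O(mb)$, and the intersections and vertex links in the nonexceptional part are unchanged up to isotopy.

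In the copy $rD$, each nonexceptional intersection of $z_+$ with $z_-$ has sign $\theta_+(r)\theta_-(r)\det r=1$. By \eqref{eqn:count} and \eqref{eqn:isotropic},
\begin{equation}\label{eqn:square}
 z\cdot z=2\,z_+\cdot z_-=2m\nu n+O(mb).
\end{equation}

The surface $F$ has $m\nu n/2+O(mb)$ double points. Resolve each of them compatibly with the orientation, which lowers $\chi$ by $2$. A vertex link can be knotted only at a vertex of an exceptional triangle. If the vertex has degree $k$, its link is a geodesic $k$-gon in $S^3$. It has a diagram with $O(k^2)$ crossings, and hence a Seifert surface of genus $O(k^2)$. Replace the cone on the link by this surface. Only $O(1)$ of the triangles at a vertex are nonexceptional, and all triangles at a vertex meet each other. So the sum of these numbers $k^2$ is $O(mb)$.

Rounding the edges gives a smoothly embedded surface $F'\subset M$ representing $z$. Each component of $F$ contains an exceptional triangle, so $F'$ has $O(mb)$ components. By \eqref{eqn:euler},
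\[
 \|F'\|\le m(2g-2)n+m\nu n+O(mb).
\]
Proposition~\ref{prop:adj} gives $z\cdot z\le\|F'\|$. We substitute \eqref{eqn:square} and divide by $m$.
\end{proof}

\begin{proof}[Proof of Main Theorem]
Let $\varepsilon>0$. Take $Y$ from Theorem~\ref{thm:exposed} and apply Proposition~\ref{prop:move}, which does not change $b(Y)/a(Y)$. Theorem~\ref{thm:inequality} gives $\nu\le2g-2+O(\varepsilon)$, with a constant independent of $Y$ and $\varepsilon$. Now let $\varepsilon\to0$.
\end{proof}

\section{Examples}\label{sec:examples}
We return to the problems posed in \cite{CP}. Let $L$ be a flag subcomplex of the boundary of a simplicial $4$-polytope. Perform stellar subdivisions at all simplices outside $L$, in order of decreasing dimension. The result $K$ is again the boundary of a simplicial $4$-polytope. Its simplices are the joins of a possibly empty $\sigma\in L$ with the barycenters of a chain of simplices outside $L$ containing $\sigma$. Hence $K$ is flag, and $L$ is a full subcomplex of it.

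\subsection{A flag sphere without symplectic covers}
\begin{theorem}\label{thm:flag}
There is a simplicial $4$-polytope with flag boundary $K$ such that no finite cover of $\RZ_K$ admits a symplectic form.
\end{theorem}
\begin{proof}
Consider the cyclic polytope with vertices $p_j=(\zeta^j,\zeta^{2j})\in\C^2$, where $j\in\Z_8$ and $\zeta=e^{\pi i/4}$. Its faces $p_jp_{j+1}p_{j+2}$ form an annulus. The boundary of this annulus consists of the square $Z_+$ on the even vertices and the square $Z_-$ on the odd vertices.

Project radially to the unit sphere. The square $Z_+$ lies in the $2$-sphere where the second coordinate is real, and bounds there a disk containing $(0,1)$. The square $Z_-$ crosses this $2$-sphere at $(\pm1,0)$ and $(\pm i,0)$. The disk contains only the last two points, and these two crossings have the same direction. So $Z_+$ is unknotted and the linking number is $\pm2$. Thus $Z_+\cup Z_-$ is a $(2,\pm4)$ torus link. Orient the squares so that $Z_+-Z_-$ bounds the annulus, and orient the sphere so that the linking number is $2$. Then $Z_++Z_-$ is a closed $2$-braid with four crossings, and bounds a Seifert surface with $\chi=-2$.

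Let $K$ be obtained as above from $L=Z_+\cup Z_-$, and let $m$ be its number of vertices. The manifold $\RZ_K$ is a union of cones on $K$, indexed by $r\in\{\pm1\}^m$. Put $\theta_+(r)=\prod_{i\in Z_+}r_i$ and $\theta_-(r)=\prod_{i\notin Z_+}r_i$. Then
\[
 z_\pm=\sum_r\theta_\pm(r)\,r\cdot\operatorname{cone}(Z_\pm)
\]
is a disjoint union of oriented coordinate tori $\RZ_{Z_\pm}$. As in \eqref{eqn:isotropic}, we have $z_\pm\cdot z_\pm=0$. The two cycles meet only at the $2^m$ cone points, each of which contributes $2$ to $z_+\cdot z_-$.

Remove small balls about the cone points from $z_++z_-$. Insert the Seifert surface where $\theta_+(r)=\theta_-(r)$, and the annulus elsewhere. After smoothing, we obtain an embedded oriented surface $F$ without spherical components such that
\[
 F\cdot F=4\cdot2^m,\qquad-\chi(F)=2\cdot2^m+2\cdot2^{m-1}=3\cdot2^m .
\]
A mirror image of $F$ has the same properties for the opposite orientation. In a finite cover, both numbers are multiplied by the degree. So, for either orientation of any finite cover, some connected surface violates the inequality of Theorem~\ref{thm:adj}.

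It remains to check that $b^+>1$. The signature of $\RZ_K$ is zero, because it admits a reflection. Since the squares are linked, $\widetilde H^1(K_\omega;\Q)\ne0$ whenever $\omega$ contains $Z_+$ and misses $Z_-$. Hence $b_2\ge4$ by \eqref{eqn:CP}, and $b^\pm>1$ in all finite covers.
\end{proof}

\subsection{Generation in degree one}
Choi and Park \cite{CP} conjectured that the boundary $K$ of an even-dimensional simplicial polytope is flag if and only if $H^*(\RZ_K;\Q)$ is generated in degree one.

\begin{proposition}\label{prop:degreeone}
There is a simplicial $4$-polytope with flag boundary $K$ such that $H^*(\RZ_K;\Q)$ is not generated in degree one.
\end{proposition}
\begin{proof}
In the cyclic $4$-polytope with vertex set $\Z_7$, let $L$ be the M\"obius band formed by the triangles $\{j,j+1,j+2\}$. It is flag, and its non-edges form a $7$-cycle. So a disconnected full subcomplex of $L$ has at most three vertices. By the grading \eqref{eqn:CP}, products of two classes in $H^1(\RZ_L;\Q)$ involve only weights with at most six elements. However, the summand $\widetilde H^1(L;\Q)\cong\Q$ of $H^2(\RZ_L;\Q)$ has a weight with seven elements.

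Let $K$ be obtained from $L$ as above. Since $L$ is a full subcomplex, $\RZ_L$ is a retract of $\RZ_K$. So $H^*(\RZ_K;\Q)$ surjects onto a graded ring which is not generated in degree one.
\end{proof}

The proof of Theorem~\ref{thm:flag} is special to dimension four, and the proof of the Main Theorem uses incompressibility to reduce to free groups. This leaves two questions.

\begin{question}
Let $K$ be the flag boundary of a simplicial $2n$-polytope with $n\ge3$. Does $\RZ_K$ admit a symplectic form?
\end{question}

\begin{question}
Does $|F\cdot F|\le\|F\|$ hold for every closed oriented surface $F$, compressible or not, which is smoothly embedded in an oriented complete hyperbolic $4$-manifold?
\end{question}

\end{document}
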